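\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\reals{{\mathbb R}}
\def\complex{{\mathbb C}}
\def\E{{\mathbb E}}
\def\Prob{{\mathbb P}}
\def\one{{\mathbf 1}}
\def\eps{\varepsilon}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\cR{{\mathcal R}}
\newcommand{\norm}[1]{\|#1\|}

\title[Distinct simplex volumes via heights]{Distinct simplex volumes on rational normal curves via heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Any $N$ points on the moment curve in $\reals^d$, or on any other rational normal curve, are shown to span simplices of $\gtrsim_{d,\eps}N^{d-\eps}$ distinct volumes. The exponent $d$ is sharp; the exponents known before were below $\frac52$ in every dimension. In particular, $N$ points on an irreducible conic determine $N^{2-o(1)}$ triangle areas, and $N$ complex numbers determine $N^{k-1-o(1)}$ discriminants of degree $k$. The proof uses the product formula to show that many simplices of equal volume must belong to a volume-preserving motion along the curve, and then rules this motion out.
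\end{abstract}

\maketitle

\section{Introduction}

For a finite set $P\subset\reals^d$, where $d\ge2$, write
\[V(P):=\{\operatorname{vol}(\operatorname{conv}\{p_0,\ldots,p_d\})\,\,|\,\,p_0,\ldots,p_d\in P\}.\]
Erd\H{o}s, Purdy and Straus \cite{eps} asked how small $|V(P)|$ can be when $P$ spans $\reals^d$. The answer has order $|P|$; see Pinchasi \cite{pinchasi} for the exact value in the plane and Dumitrescu and T\'oth \cite{dt} for higher dimensions. The standard extremal examples lie on a few parallel lines, and points on a single irreducible curve are expected to determine far more volumes. The basic case is the following.

\begin{problem}\label{problem}
How few distinct volumes can be determined by $N$ points on the moment curve $\{(t,t^2,\ldots,t^d)\,\,|\,\,t\in\reals\}$?
\end{problem}

The volume is then a Vandermonde determinant in the parameters, so this is an expansion problem of the type introduced by Elekes and R\'onyai \cite{er}. The expansion theorems of Raz, Sharir and de Zeeuw \cite{rsz} and of Raz and Shem-Tov \cite{rst} give the exponent $\frac32$. The best earlier bound known to us is due to Jahn and Raz.

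\begin{theorem}[Jahn-Raz \cite{jr}]\label{thm:jr}
Let $P$ be a finite subset of the moment curve in $\reals^d$ and let $\eps>0$. Then,
\[|V(P)|\gtrsim_{d,\eps}|P|^{\frac{5d-4}{2d}-\eps}.\]
\end{theorem}

This exponent stays below $\frac52$ however large $d$ is. We will show that the correct exponent in Problem~\ref{problem} is $d$.

\subsection{Rational normal curves}

The argument does not distinguish between the moment curve and its projective images.

\begin{definition}[Rational normal curve]
A \emph{rational normal curve} in $\reals^d$ is the set of real points of an irreducible algebraic curve of degree $d$ in $\complex^d$ which is not contained in a hyperplane.
\end{definition}

In the plane, these are the irreducible conics. For even $d$, a second example is the trigonometric moment curve
\[t\mapsto(\cos t,\sin t,\cos2t,\sin2t,\ldots,\cos\tfrac d2t,\sin\tfrac d2t).\]

\begin{theorem}\label{thm:examples}
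For every $N$, the moment curve and the trigonometric moment curve each contain a set $P$ of $N$ points with $|V(P)|\le N^d$.
\end{theorem}

\begin{proof}
On either curve, the shift $t\mapsto t+s$ is induced by an affine map of determinant $1$. Take the points with parameters $\frac1N,\frac2N,\ldots,1$. The volume of a simplex depends only on the $d$ gaps between the consecutive parameters of its vertices, and each gap takes at most $N$ values.
\end{proof}

\subsection{Main results}

These examples are optimal up to a factor $N^{o(1)}$, even if one vertex of the simplex is held fixed.

\begin{theorem}\label{thm:volumes}
Let $d\ge2$ and $\eps>0$, and let $P$ be a non-empty finite subset of a rational normal curve in $\reals^d$. Then there exists $p\in P$ such that the simplices with one vertex at $p$ and the other vertices in $P$ have $\gtrsim_{d,\eps}|P|^{d-\eps}$ distinct volumes.
\end{theorem}

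\begin{remark}
The implicit constant does not depend on the curve. For $d=2$, the theorem says that $N$ points on an irreducible conic determine $\gtrsim_\eps N^{2-\eps}$ triangle areas, which is sharp up to $\eps$ for the regular $N$-gon.
\end{remark}

We deduce Theorem~\ref{thm:volumes} from a statement about complex numbers. Given a non-zero polynomial $q\in\complex[X]$ of degree at most $d$, put
\[F(x_0,\ldots,x_d):=\frac{\prod_{0\le i<j\le d}(x_j-x_i)}{q(x_0)\cdots q(x_d)}.\]

\begin{theorem}\label{thm:general}
Let $d\ge2$ and $\eps>0$, and let $A\subset\complex$ be a non-empty finite set containing no root of $q$. Then there exists $a\in A$ such that
\[|F(\{a\}\times A^d)|\gtrsim_{d,\eps}|A|^{d-\eps}.\]
\end{theorem}

The choice $q=1$ gives the next result. Arithmetic progressions show that its exponent is sharp.

\begin{corollary}
Let $k\ge3$ and $\eps>0$. The monic polynomials of degree $k$ with all roots in a finite set $A\subset\complex$ have $\gtrsim_{k,\eps}|A|^{k-1-\eps}$ distinct discriminants.
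\end{corollary}

\subsection{Outline of proof}

No incidence bound is used. We may suppose that $A$ lies in a number field, and the guiding example is a set of integers. There, each difference $x_j-x_0$ divides the Vandermonde determinant. If $x_0$ and the determinant are known, a little extra information tells us a few primes modulo which $x_j\equiv x_0$, and this confines $x_j$ to a small set.

In Section~\ref{sect:height}, we reduce to the case where all points of $A$ have comparable height $S$. We also show that the value of $F$ detects most of the places at which two of its arguments are close.

In Section~\ref{sect:local}, we choose a random tuple $x$ and reveal some randomly chosen congruences between $x_0$ and $x_j$. By the product formula, $x_0$ and $x_j$ still behave as independent samples from a common measure. If $F$ takes too few values, then much entropy survives. Two propositions describe what this forces: $S$ is large, and the surviving candidates for $x_j$ all satisfy nearly the same congruences. Their proofs rest on an equidistribution lemma and are postponed to Section~\ref{sect:equi}.

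In Section~\ref{sect:motion}, the congruences between $x_i$ and $x_j$ for $i,j\ge1$ are used to place the surviving tuples in a one-parameter family, in which $x_0$ is fixed and the other coordinates move by M\"obius transformations. The family contracts the tuple to the point $x_0$, so $F$ cannot be a non-zero constant along it.

Several of these ideas are borrowed. Reading the product formula as an identity for nested partitions, with random grids at the archimedean places, and combining it with a variance estimate, comes from the proof of the weak pinned distance theorem \cite{openai}; so does the separate treatment of bounded and unbounded height. The variance estimate is a form of Gallagher's larger sieve \cite{gallagher} and of the energy method in equidistribution \cite{frl}. We decide when to stop revealing congruences by the entropy pigeonhole argument of \cite{rt}. Turning many coincidences on a curve into a motion along it, which is then analyzed, is a technique used for distances and areas in \cite{charalambides}. The proof below uses no theorem from these papers.

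\section{Technical prerequisites}\label{sect:prereq}

\subsection{Preliminaries}

We write $X\lesssim Y$ or $X=O(Y)$ if $X\le CY$ for a constant $C$ depending only on $d$ and on any parameters shown as subscripts. Logarithms are natural and $t_+=\max\{t,0\}$.

\begin{lemma}\label{lemma:three}
Let $E_1,\ldots,E_k$ be sets of measure at least $\alpha V$ in a space of measure at most $V$. If $k\ge6\alpha^{-3}$, then three of them, with distinct indices, have an intersection of measure at least $\frac12\alpha^3V$.
\end{lemma}

\begin{proof}
By H\"older's inequality, $\int(\sum_i\one_{E_i})^3\ge k^3\alpha^3V$. The terms with a repeated index contribute at most $3k^2V$.
\end{proof}

\subsection{Heights}\label{sect:heights}

Let $K$ be a number field; see \cite{bg} for background. Each place $v$ carries the absolute value $|\cdot|_v$ extending the usual real or $p$-adic one, and the weight $w_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. For a function $g=(g_v)$ on the places, write
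\[\int g=\sum_vw_vg_v,\qquad\norm g=\int|g|.\]
The product formula states that $\int\log|z|=0$ for $z\in K\setminus\{0\}$. Let $\iota$ be the indicator function of the archimedean places, so that $\norm\iota=1$.

\begin{definition}[Frame]
A \emph{frame} is a choice, for each place $v$, of a matrix $G_v\in GL_2(\overline{K_v})$ with $|\det G_v|_v=1$, equal to the identity for all but finitely many $v$.
\end{definition}

Put $\hat x=(x,1)$ for $x\in K$ and $\hat\infty=(1,0)$. Given a frame, let $N_v(x)$ be the Euclidean norm of $G_v\hat x$ if $v$ is archimedean, and its maximum norm otherwise. The \emph{height} of $x\in K\cup\{\infty\}$ and the \emph{proximity} of two distinct points are
\[h(x)=\int\log N(x),\qquad p_v(x,y)=-\log\frac{|\hat x\wedge\hat y|_v}{N_v(x)N_v(y)}\ge0.\]
At a finite place, $e^{-p_v}$ is an ultrametric. At an archimedean place, it is the Euclidean distance on a sphere of diameter $1$ in $\reals^3$. For distinct points we therefore have
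\begin{equation}\label{eq:ultra}
p(x,z)\ge\min\{p(x,y),p(y,z)\}-\iota,
\end{equation}
and the product formula gives
\begin{equation}\label{eq:product}
\norm{p(x,y)}=h(x)+h(y).
\end{equation}

\begin{remark}\label{remark:floor}
The squared distances between three points on such a sphere add up to at most $\frac94$, so the three proximities add up to at least $\frac32\log\frac43$. By \eqref{eq:product}, one of the three points has height at least $\frac14\log\frac43$. Thus, in any frame, at most two points have height less than $\frac1{20}$.
\end{remark}

\subsection{Cells}\label{sect:cells}

Fix a frame and a finite set $A\subset K$. We represent the proximity by partitions of $A$ which become finer as a parameter $s\ge0$, the \emph{depth}, increases.

At a finite place $v$, the partition at depth $s$ consists of the classes of the equivalence relation $p_v(x,y)>s$, where $p_v(x,x)=\infty$. We set $R=0$ there.

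At an archimedean place, take a random nested system of dyadic grids of cubes in $\reals^3$. Its orientation and position are uniformly random, and its side lengths are $2^{j+U}$, $j\in\mathbb Z$, with $U$ uniform in $[0,1)$. The law of this system is invariant under similarities. Let $e^R$ be the side of the smallest cube containing the sphere. Then $R\ge0$ and $\Prob(R>s)\lesssim e^{-s}$. The partition at depth $s$ is induced by the cubes whose side lies in $(\frac12e^{R-s},e^{R-s}]$. It has at most $8e^{3s}$ parts.

Let $\Omega$ consist of the finite places, with masses $w_v$, and of the pairs formed by an archimedean place $v$ and a grid system, with $w_v$ times the law of the system. We regard functions on the places as functions on $\Omega$. For $\omega\in\Omega$ and distinct $x,y\in A$, let $\pi_\omega(x,y)$ be the measure of the set of depths at which $x$ and $y$ lie in the same part.

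At a finite place, $\pi=p$. At an archimedean place, $\pi(x,y)=R-\log\sigma$, where $\sigma$ is the side of the smallest cube containing both points. Similarity invariance shows that the mean of $\pi(x,y)$ over the grid system is $p_v(x,y)+c_0$ for an absolute constant $c_0$. Since the two points are at distance at most $\sqrt3\,\sigma$, we also obtain
\begin{equation}\label{eq:grid}
\pi(x,y)\le p(x,y)+R+\iota,\qquad\int_\Omega|\pi(x,y)-p(x,y)|\lesssim1.
\end{equation}

\begin{definition}[Cell]
A \emph{cell} is a triple $(\omega,s,C)$, where $C$ is a part of the partition at $\omega$ and depth $s$. The set of cells carries the measure $m$ given by $d\omega\,ds$ and counting measure on the parts. We write $m_\omega$ for the corresponding measure on the cells over a single $\omega$.
\end{definition}

We denote a cell simply by $C$. Two cells over the same $\omega$ are nested or disjoint. If $\cC(x,y)$ is the set of cells containing two distinct points $x$ and $y$, then
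\begin{equation}\label{eq:mass}
m(\cC(x,y))=h(x)+h(y)+c_0.
\end{equation}

\subsection{Information}

We write $H$, $I$ and $D$ for entropy, mutual information and relative entropy. Besides the chain rule, we need the following standard facts; see \cite{pw} for background.
\begin{enumerate}
\item[(I1)] $I(X;Y\,|\,W)\le\E\,D(\operatorname{law}(Y\,|\,X,W)\,\|\,Q_W)$ for any probability measures $Q_W$ depending only on $W$, with equality for $Q_W=\operatorname{law}(Y\,|\,W)$.
\item[(I2)] If $Y_1,\ldots,Y_k$ are conditionally independent given $(X,W)$, then $I(X;Y_1,\ldots,Y_k\,|\,W)\le\sum_iI(X;Y_i\,|\,W)$.
\item[(I3)] If $\alpha$ is supported on a set $E$, then $D(\alpha\,\|\,\beta)\ge-\log\beta(E)$.
\item[(I4)] The relative entropy of two Poisson processes with integrable intensities $\alpha$ and $\beta$ is $\int(\alpha\log(\alpha/\beta)-\alpha+\beta)$.
\end{enumerate}

\section{Step 1: Reduction to points of comparable height}\label{sect:height}

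\begin{proof}[Proof of Theorem~\ref{thm:volumes} from Theorem~\ref{thm:general}]
By the classification of curves of minimal degree \cite[Lecture 18]{harris}, the complex curve has a parametrization $\gamma=(q_1/q,\ldots,q_d/q)$, where $q,q_1,\ldots,q_d$ is a basis of the polynomials of degree at most $d$. After a M\"obius change of parameter, $P=\gamma(A)$ for a set $A\subset\complex$ of $|P|$ points containing no root of $q$. The determinant with rows $(1,\gamma(x_i))$ is a fixed non-zero multiple of $F(x_0,\ldots,x_d)$. It is real for $x_i\in A$, and the volume determines it up to sign.
\end{proof}

The rest of the paper proves Theorem~\ref{thm:general}. Suppose that it fails. Then there exist $\kappa\in(0,1)$ and a sequence of pairs $(A,q)$, with $N=|A|\to\infty$, such that
\begin{equation}\label{eq:few}
|F(\{a\}\times A^d)|\le N^{d-2\kappa}\qquad\text{for all }a\in A.
\end{equation}
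The notation $o(\cdot)$ refers to this sequence, with all auxiliary parameters held fixed.

We may take $q$ monic. The $\mathbb Q$-algebra generated by $A$, the roots of $q$ and the inverses of all $q(a)$ and $a-a'$, for distinct $a,a'\in A$, has a homomorphism to $\overline{\mathbb Q}$ by the Nullstellensatz. This homomorphism is injective on $A$ and preserves \eqref{eq:few}. So we may assume that $A$ and the roots of $q$ lie in a number field $K$. No constant below depends on $K$.

List the roots as $r_1,\ldots,r_d$, with multiplicity, adding copies of $\infty$ if $\deg q<d$. In any frame, put $u(x)=\sum_lp(x,r_l)$. For a tuple of distinct points of $A$, the norms $N_v(x_i)$ cancel in $F$, which gives
\begin{equation}\label{eq:Phi}
\Phi:=-\log|F|-(d+1)\sum_l\log N(r_l)=\sum_{i<j}p(x_i,x_j)-\sum_iu(x_i).
\end{equation}
The function $\Phi$ on the places depends on the tuple only through the value of $F$.

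\begin{lemma}\label{lemma:high}
There is a constant $C=C(d)$ with the following property. Suppose that $S\ge\frac1{20}$ and that, in some frame, $h\le S$ on a set $A'\subset A$ of at least $2d+2$ points. If some root $r_l$ or some point of $A$ has height greater than $CS$, then $|F(\{a\}\times A^d)|\gtrsim|A'|^d$ for some $a\in A$.
\end{lemma}

\begin{proof}
By \eqref{eq:product}, $h\ge-S$ on $A'$. We begin with an observation. Let $z\notin A'$, let $\ell\ge0$ be a function on the places with $\norm\ell\le5d(d+1)X$, and for $y\in A'$ put
\[E_y=\{(v,s)\,\,|\,\,0<s<\min\{p_v(y,z),\ell_v\}\}.\]
By \eqref{eq:ultra}, two of these sets meet in measure at most $2S+1\le22S$. If $X/S$ is large in terms of $d$, Lemma~\ref{lemma:three} shows that only $O(1)$ of them have measure at least $X/2$.

Let $z$ be a root of greatest height $X$, and suppose first that $X>C_1S$ for a large constant $C_1$. For a tuple of distinct points of $A'$, \eqref{eq:Phi} gives $\norm\Phi\le3d(d+1)X$ and
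\[p(x_i,z)\le|\Phi|+\sum_{j<l}p(x_j,x_l).\]
The left side has norm at least $X-S$ and the sum has norm $O(S)$. With $\ell=|\Phi|$, each $E_{x_i}$ thus has measure at least $X/2$. So each value of $F$ is taken by $O(1)$ such tuples, and any $a\in A'$ will do.

Suppose next that all roots have height at most $C_1S$ and that $a\in A$ has height $X>CS$, where $C$ is much larger than $C_1$. For $x_0=a$ and distinct $x_1,\ldots,x_d\in A'$,
\[p(x_i,a)\le|\Phi|+u(a)+\sum_{j\ge1}u(x_j),\]
and the last sum has norm $O(C_1S)$. The observation applies with $z=a$ and $\ell=|\Phi|+u(a)$, and again each value is taken $O(1)$ times.
\end{proof}

\begin{proposition}\label{prop:regular}
After replacing $A$ by a subset of size $n\to\infty$, there exist a frame and a number $S\ge\frac1{20}$ such that:
\begin{enumerate}
\item $S\le h\le\frac32S$ on $A$, and $h(r_l)\lesssim S$ for every $l$.
\item Uniformly over all frames, only $o(n)$ points of $A$ have height less than $S$.
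\item $|F(\{a\}\times A^d)|\le n^{d-\kappa}$ for every $a\in A$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $k\ge3$, let $S(k)$ be the infimum, over all frames, of the $k$-th smallest height of a point of $A$. By Remark~\ref{remark:floor}, $S(k)\ge\frac1{20}$. Let $n_0=\lceil N^{1-\kappa/d}\rceil$. Lemma~\ref{lemma:high} and \eqref{eq:few} give $S(N)\le CS(n_0)$. Dividing $[n_0,N]$ into $O(1)$ geometric steps, we find $n_0\le n_1<n_2\le N$ with $n_2/n_1\to\infty$ and $S(n_2)\le\frac54S(n_1)$.

Put $S=S(n_1)$. Choose a frame and $n_2$ points of height at most $\frac32S$, and delete those of height less than $S$. In any frame, fewer than $n_1$ points have height less than $S$. So $n\ge n_2-n_1\ge n_0$ points remain, and (2) holds. The bound for the roots follows from Lemma~\ref{lemma:high}, and (3) holds because $n_0^{d-\kappa}\ge N^{d-2\kappa}$.
\end{proof}

We keep this set and this frame from now on. Condition (2) implies that a typical third point does not share all of the proximity between two given points.

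\begin{lemma}\label{lemma:third}
Let $b,c\in A$ be distinct. Then all but $o(n)$ points $a\in A$ satisfy
\[\norm{(p(b,c)-p(a,b))_+}\ge\tfrac12S-2.\]
\end{lemma}

\begin{proof}
Choose $\beta_v,\gamma_v,\lambda_v\in\overline{K_v}$ with absolute values $N_v(b)$, $N_v(c)$ and $e^{-p_v(b,c)/2}$. The linear maps
\[\hat x\mapsto\lambda_v^{-1}\big(\beta_v^{-1}\,\hat x\wedge\hat b,\ \gamma_v^{-1}\,\hat x\wedge\hat c\big)\]
have determinants of absolute value $1$. All but finitely many preserve the maximum norm and may be replaced by the identity, so they define a frame. For $a\ne b,c$, the new height satisfies
\[h'(a)\le h(a)-\int\min\{p(a,b),p(a,c)\}+\tfrac12\norm{p(b,c)}+1.\]
By \eqref{eq:ultra}, the minimum is at least $p(b,c)-(p(b,c)-p(a,b))_+-\iota$. Since $h(a)\le\frac32S$ and $\norm{p(b,c)}\ge2S$, it follows that
\[h'(a)\le\tfrac12S+\norm{(p(b,c)-p(a,b))_+}+2.\]
But $h'(a)\ge S$ for all but $o(n)$ points $a$.
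\end{proof}

From now on, $x=(x_0,\ldots,x_d)$ is a uniformly random tuple of distinct points of $A$, and we write $a=x_0$ and $F=F(x)$. Let $\bar u$ be the average of $u$ over $A$, and set
\[\ell=|\Phi|+\bar u+\iota.\]
This function is determined by $F$ and always satisfies $\norm\ell\lesssim S$. The poles of $F$ can cancel a proximity in \eqref{eq:Phi}, but the next lemma shows that $\ell$ still bounds most of it.

\begin{lemma}\label{lemma:dominate}
For $i\ne j$ and $M\ge1$, the function $p=p(x_i,x_j)$ satisfies
\[\E\int p\,\one_{p>M\ell}\lesssim S/M.\]
\end{lemma}

\begin{proof}
Write $u_k=u(x_k)$ and $u^*=\sum_{k\ne i,j}u_k$. We claim that
\[p\le|\Phi|+2\min\{u_i,u_j\}+u^*+d\iota.\]
At a place where $|p(x_i,r_l)-p(x_j,r_l)|\le\iota$ for every $l$, this follows from \eqref{eq:Phi}. At a place where, say, $p(x_j,r_l)>p(x_i,r_l)+\iota$, inequality \eqref{eq:ultra} forces $p\le p(x_i,r_l)+\iota\le\min\{u_i,u_j\}+\iota$.

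We may assume that $M\ge4d$. If $p>M\ell$, the claim shows that either $u^*>M\bar u/4$, or else $p\le4u_i$ and $u_j>M\bar u/4$. Given the other coordinates, each $u_k$ has mean at most $2\bar u$. By Markov's inequality, at each place,
\[\E\,p\,\one_{p>M\ell}\lesssim(\E\,p+\bar u)/M.\]
Now sum over the places.
\end{proof}

\section{Step 2: Revealing random congruences}\label{sect:local}

Fix a small constant $\delta=\delta(d,\kappa)>0$, to be chosen in Lemma~\ref{lemma:survive}, and let $T=\lceil\delta\log n\rceil$. Fix $1\le j\le d$ for the moment, and write $b=x_j$. Given $x$, let $\Lambda^1,\ldots,\Lambda^T$ be independent Poisson processes on $\cC(a,b)$ with intensity $m/S$. Each of them carries little information once $F$ is known.

\begin{lemma}\label{lemma:cheap}
For each $t$, we have $I(x;\Lambda^t\,|\,a,F)\lesssim1$.
\end{lemma}

\begin{proof}
Given $a$, a cell containing $a$ is specified by $(\omega,s)$, and $\Lambda^t$ has intensity $S^{-1}\one_{s<\pi}$, where $\pi=\pi_\omega(a,b)$. Put $\ell'=\ell+R$. We compare $\Lambda^t$ with the process of intensity $S^{-1}(1+s/\ell')^{-2}$, which depends only on $F$. (Where $\ell'=0$, we have $\pi=0$ by \eqref{eq:Phi}, and we take this intensity to be zero.) By (I1) and (I4),
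\[I(x;\Lambda^t\,|\,a,F)\le\frac1S\,\E\int_\Omega\big(\ell'+2\pi\log(1+\pi/\ell')\big).\]
With $p=p(a,b)$, \eqref{eq:grid} gives $\pi\le p+\ell'$. So the integrand is $\lesssim\ell'+p\log(2+p/\ell)$. Summing Lemma~\ref{lemma:dominate} over $M=1,2,4,\ldots$ shows that the expected integral is $O(S)$.
\end{proof}

Since $H(b)\le\log n$, the chain rule provides $0\le t<T$ with
\begin{equation}\label{eq:stop}
I(b;\Lambda^{t+1}\,|\,a,\Lambda^1,\ldots,\Lambda^t)\le1/\delta.
\end{equation}
Put $\Lambda=(\Lambda^1,\ldots,\Lambda^t)$, and let $B\subset A$ be the intersection of all the cells occurring in $\Lambda$, with $B=A$ if there are none. By \eqref{eq:mass}, the likelihood of $\Lambda$, as a function of $x$, is proportional to
\[e^{-th(a)/S}\one_B(a)\cdot e^{-th(b)/S}\one_B(b).\]
Let $\mu$ be the probability measure proportional to $e^{-th/S}\one_B$. Then, given $\Lambda$, the tuple $x$ is obtained by drawing $a$ and $b$ from $\mu$ and the other coordinates uniformly, all independently, and conditioning on distinctness.

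Let $\cB$ be the event $|B|\ge n^{2\delta}$. The weights $e^{-th/S}$ differ by factors of at most $n^{\delta/2}$. Hence, on $\cB$, every atom of $\mu$ has mass at most $n^{-\delta}$, and for large $n$,
\begin{equation}\label{eq:conditional}
\Prob(b=y\,|\,\Lambda,(x_i)_{i\ne j})\le2\mu(y)\qquad(y\in A).
\end{equation}
The same holds for $a$, given $\Lambda$ and the other coordinates.

\begin{lemma}\label{lemma:rare}
For $0<\theta<\frac12$,
\[\E\big[\one_\cB\,m\{C\in\cC(a,b)\,\,|\,\,\mu(C)<\theta\}\big]\le\rho(\theta)S,\]
where $\rho(\theta)$ does not depend on $n$ and tends to $0$ as $\theta\to0$.
\end{lemma}

\begin{proof}
Suppose that $\cB$ holds and that $\Lambda^{t+1}$ contains a cell with $\mu(C)<\theta$. Then $\Lambda^{t+1}$ confines $b$ to a set whose probability given $(a,\Lambda)$ is at most $2\theta$. By (I3) and \eqref{eq:stop}, this happens with probability at most $(\delta\log\frac1{2\theta})^{-1}$. On the other hand, if $X$ is the measure in the statement, then $X\lesssim S$. So the probability of seeing such a cell, given $x$ and $\Lambda$, is $1-e^{-X/S}\gtrsim X/S$.
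\end{proof}

\begin{definition}[Free coordinate]
The coordinate $j$ is \emph{free} if $\cB$ holds and the value taken by $b$ has conditional probability at most $n^{-\delta}$ given $(a,F,\Lambda)$. We denote this event by $\cG$.
\end{definition}

Carry out this construction for each $1\le j\le d$, independently given $x$, and call the results $\Lambda_1,\ldots,\Lambda_d$. Let $Z$ record $a$, $F$, all the $\Lambda_j$, the set of free coordinates, and the values of the coordinates which are not free.

\begin{lemma}\label{lemma:survive}
If $\delta$ is small enough, then with probability $\gtrsim\kappa$ the value taken by $x$ has conditional probability at most $n^{-\kappa/4}$ given $Z$.
\end{lemma}

\begin{proof}
The pair $(a,F)$ takes at most $n^{d+1-\kappa}$ values, so $H(x\,|\,a,F)\ge\kappa\log n-O(1)$. By (I2) and Lemma~\ref{lemma:cheap}, revealing the $\Lambda_j$ lowers this by $O(\delta\log n)$. If $j$ is not free, then $x_j$ lies in a set of at most $n^{2\delta}$ points determined by $(a,F,\Lambda_j)$. Therefore
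\[H(x\,|\,Z)\ge(\kappa-O(\delta))\log n-O(1)\ge\tfrac12\kappa\log n\]
for a suitable $\delta$ and large $n$. This entropy is the mean of $-\log\Prob(x\,|\,Z)$, which exceeds $(d+1)\log n+s$ with probability at most $e^{-s}$. The lemma follows.
\end{proof}

On the event in Lemma~\ref{lemma:survive}, some coordinate is free, since otherwise $Z$ would determine $x$. The following two propositions, proved in Section~\ref{sect:equi}, describe the free coordinates.

\begin{proposition}\label{prop:bounded}
Along any subsequence on which $S$ is bounded, the probability that $j$ is free tends to $0$.
\end{proposition}

\begin{proposition}\label{prop:unbounded}
Suppose that $S\to\infty$, and let $x$ and $x'$ be conditionally independent copies of the tuple given $Z$. For each $j$ and each $\eta>0$,
\[\Prob\big(x_j\ne x_j'\text{ and }\norm{p(x_j,x_j')-p(a,x_j)}>\eta S\big)\to0.\]
\end{proposition}

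\section{Step 3: Finding a motion}\label{sect:motion}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Lemma~\ref{lemma:survive} and Proposition~\ref{prop:bounded}, $S\to\infty$. By Lemmas~\ref{lemma:survive} and \ref{lemma:dominate}, there is a constant $M=M(d,\kappa)$ such that, with probability $\gtrsim\kappa$,
\begin{equation}\label{eq:good}
\Prob(x\,|\,Z)\le n^{-\kappa/4}\quad\text{and}\quad\int p(x_i,x_j)\one_{p(x_i,x_j)>M\ell}\le\tfrac18S\ \text{ for all }i\ne j.
\end{equation}

Let $k$ be a large constant, and take copies $x^1,\ldots,x^k$ of the tuple which are conditionally independent given $Z$. They share $a$, $F$ and $\ell$. By Jensen's inequality, they all satisfy \eqref{eq:good} with probability bounded away from $0$. The probability that they do so and are not distinct is at most $k^2n^{-\kappa/4}$. Lemma~\ref{lemma:third} and Proposition~\ref{prop:unbounded} exclude only events of probability $o(1)$. We can therefore fix distinct tuples $x^1,\ldots,x^k$ with the following properties, for all distinct $i,j\ge1$.
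\begin{enumerate}
\item[(a)] If $x_j^\alpha\ne x_j^\beta$, then $\norm{p(x_j^\alpha,x_j^\beta)-p(a,x_j^\alpha)}=o(S)$.
\item[(b)] Each of the sets
\[E_{ij}^\alpha=\{(v,s)\,\,|\,\,p_v(a,x_i^\alpha)<s<\min\{p_v(x_i^\alpha,x_j^\alpha),M\ell_v\}\}\]
has measure at least $\frac12S-2-\frac18S\ge\frac14S$.
\end{enumerate}

The sets in (b) lie in a space of measure $M\norm\ell\lesssim MS$. By Lemma~\ref{lemma:three}, there is a constant $c=c(d,\kappa)>0$ such that, for each $(i,j)$, any sufficiently large subfamily contains three tuples whose sets $E_{ij}^\alpha$ meet in measure at least $cS$. Color each triple of tuples by the set of pairs $(i,j)$ for which this happens. Color each pair of tuples by the set of coordinates in which they agree. Ramsey's theorem gives a subfamily, as large as we wish if $k$ is large, which is homogeneous for both colorings. In this subfamily, each coordinate is either constant or takes distinct values. Moreover, any three members, labelled $1,2,3$ in any order, satisfy
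\begin{equation}\label{eq:shared}
\int\Big(\min_{\alpha=1,2,3}p(x_i^\alpha,x_j^\alpha)-p(a,x_i^1)\Big)_+\ge cS
\end{equation}
for all distinct $i,j\ge1$.

The tuples are distinct, so some coordinate $i$ takes distinct values. If another coordinate $j\ge1$ were constant, then \eqref{eq:ultra} and \eqref{eq:shared} would give $\norm{p(x_i^1,x_i^2)-p(a,x_i^1)}\ge cS-1$, contrary to (a). Hence every coordinate $j\ge1$ takes distinct values.

Put $y_j^\alpha=(x_j^\alpha-a)^{-1}$. We claim that the points $(y_1^\alpha,y_j^\alpha)$ are collinear for each $j\ge2$. Take three members, labelled $1,2,3$, and let $\Delta$ be the determinant with rows $(1,y_1^\alpha,y_j^\alpha)$. Write $g_i=p(a,x_i^1)$ and $\lambda=2\log N(a)$, and let $e$ stand for any function on the places with $\norm e=o(S)$. For distinct $z,z'\ne a$,
\[-\log\big|(z-a)^{-1}-(z'-a)^{-1}\big|=\lambda+p(z,z')-p(a,z)-p(a,z').\]
By (a), each of $p(a,x_i^\alpha)$ and $p(x_i^\alpha,x_i^\beta)$ equals $g_i+e$. Hence, for $\alpha\ne\beta$,
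\begin{align}
-\log|y_i^\alpha-y_i^\beta|&=\lambda-g_i+e,\label{eq:same}\\
-\log|y_j^\alpha-y_1^\alpha|&=\lambda-g_1-g_j+p(x_1^\alpha,x_j^\alpha)+e.\label{eq:cross}
\end{align}
We estimate $\Delta$ in two ways. First, it is a difference of two products of the form $(y_1^\alpha-y_1^\beta)(y_j^\alpha-y_j^\gamma)$. Second, after subtracting the second column from the third, it is a signed sum of three products $(y_j^\alpha-y_1^\alpha)(y_1^\beta-y_1^\gamma)$. Using \eqref{eq:same} and \eqref{eq:cross}, and taking the better bound at each place,
\[-\log|\Delta|\ge(\lambda-g_1)+(\lambda-g_j)+\Big(\min_\alpha p(x_1^\alpha,x_j^\alpha)-g_1\Big)_++e.\]
By \eqref{eq:same} and the product formula, the first two terms have integral $o(S)$. By \eqref{eq:shared}, the third has integral at least $cS$. The product formula therefore forces $\Delta=0$ for large $n$, which proves the claim.

Thus $y_j^\alpha=s_jy_1^\alpha+t_j$ throughout the subfamily, for constants $s_j\ne0$ and $t_j$, where $s_1=1$ and $t_1=0$. All of its members belong to the motion
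\[y\mapsto\Big(a,\ a+\frac1{s_1y+t_1},\ \ldots,\ a+\frac1{s_dy+t_d}\Big).\]
Along this motion, $F$ is a rational function of $y$ of degree $O(1)$. It tends to $0$ as $y\to\infty$, because every coordinate tends to $a$ and $q(a)\ne0$. So it takes each non-zero value only $O(1)$ times. It takes the same non-zero value at all the $y_1^\alpha$, which is a contradiction if $k$ is large enough.
\end{proof}

\section{Proof of the results on free coordinates}\label{sect:equi}

It remains to prove Propositions~\ref{prop:bounded} and \ref{prop:unbounded}. We fix $j$ and return to the notation $b$, $\Lambda$, $\mu$, $\cB$, $\cG$ of Section~\ref{sect:local}.

For a constant $0<\theta<\frac12$, let $\cC_\theta$ be the set of cells with $\mu(C)\ge\theta$. On $\cB$, and for large $n$, each such cell contains both $a$ and $b$ with probability at least $\theta^2/2$ given $\Lambda$. Consequently,
\begin{equation}\label{eq:big}
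m_\omega(\cC_\theta)\le2\theta^{-2}\,\E[\pi_\omega(a,b)\,|\,\Lambda],\qquad m(\cC_\theta)\lesssim\theta^{-2}S.
\end{equation}

\subsection{Equidistribution}

Both propositions come from the next lemma. It says that information which leaves $b$ undetermined reveals almost nothing about which large cells contain $b$.

\begin{lemma}\label{lemma:sieve}
Let $Y$ be a random variable such that, on $\cG$, the value taken by $b$ has conditional probability at most $2n^{-\delta}$ given $(Y,\Lambda)$. Let $\phi$ be a function of a cell, of $Y$ and of $\Lambda$, bounded independently of $n$. Then,
\[\E\Big[\one_\cG\int_{\cC_\theta}\phi\cdot(\one_C(b)-\mu(C))\,dm\Big]=o(S).\]
The same statement holds with $a$ in place of $b$.
\end{lemma}

\begin{remark}
By the definition of $\cG$, the hypothesis holds for $Y=(a,F)$. By \eqref{eq:conditional}, it also holds, for $a$ or for $b$, when $Y$ consists of other coordinates of $x$.
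\end{remark}

\begin{proof}
Let $\sigma=\Prob(\cG\,|\,Y,\Lambda)$, and let $\nu$ be the law of $b$ given $Y$, $\Lambda$ and $\cG$. The expectation in the lemma equals
\[\E\Big[\sigma\int_{\cC_\theta}\phi\cdot(\nu(C)-\mu(C))\,dm\Big].\]
By \eqref{eq:big}, the event $\sigma<n^{-\delta/2}$ contributes $o(S)$. Off this event, all atoms of $\nu$ and $\mu$ have mass at most $2n^{-\delta/2}$.

Fix $\theta'<\theta$. For probability measures $\alpha,\beta$ on $A$, put
\[Q(\alpha,\beta)=\sum_{y\ne y'}\alpha(y)\beta(y')\,m(\cC(y,y')\setminus\cC_{\theta'})\ge0.\]
If $\alpha,\beta\in\{\mu,\nu\}$, then the terms $y=y'$ are negligible, and \eqref{eq:mass} and \eqref{eq:big} give
\[\int_{\cC_{\theta'}}\alpha(C)\beta(C)\,dm=\int h\,d\alpha+\int h\,d\beta+c_0-Q(\alpha,\beta)+o(S).\]
The heights and the constant cancel when we expand the square, leaving
\[\int_{\cC_{\theta'}}(\nu(C)-\mu(C))^2\,dm\le2Q(\nu,\mu)+o(S).\]
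Now $\E[\sigma\nu\,|\,\Lambda]\le2\cdot\one_\cB\,\mu$ by \eqref{eq:conditional}. Also, given $\Lambda$, the law of $(a,b)$ is at least $\mu\times\mu$ off the diagonal. So Lemma~\ref{lemma:rare} gives $\E[\sigma Q(\nu,\mu)]\le2\rho(\theta')S$. By the Cauchy-Schwarz inequality and \eqref{eq:big}, the expectation in the lemma is at most
\[O\big(\theta^{-1}\rho(\theta')^{1/2}\sup|\phi|\big)S+o(S)\]
in absolute value. Since $\theta'$ is arbitrary, this proves the lemma for $b$. The proof for $a$ is identical.
\end{proof}

\subsection{Bounded height}

Here we use the archimedean places. If $F$ is not small at such a place, then $b$ is unlikely to be very near $a$ there, and this is incompatible with equidistribution.

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
Let $M$ be a large constant and $\theta=(16Me^{3M+3})^{-1}$. On the cells of $\cC_\theta$ which lie over an archimedean place and have depth in $[M,M+1]$, set
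\[\phi=\frac{\one_C(a)}{\mu(C)}\,\one_{\Phi\le M/2},\]
and set $\phi=0$ on all other cells. Since $S$ is bounded, Lemma~\ref{lemma:sieve} with $Y=(a,F)$ gives
\begin{equation}\label{eq:compare}
\E\Big[\one_\cG\int\phi\cdot\mu(C)\,dm\Big]=\E\Big[\one_\cG\int\phi\cdot\one_C(b)\,dm\Big]+o(1).
\end{equation}

Each partition involved has at most $8e^{3M+3}$ parts. So the probability that $\cB$ holds and the part containing $a$ has $\mu$-measure less than $\theta$ is at most $1/M$. The archimedean places with $\Phi>M/2$ have total weight $O(S/M)$. Hence the left side of \eqref{eq:compare} is at least $\Prob(\cG)-O(S/M)$.

If $\phi\cdot\one_C(b)\ne0$, then $\pi(a,b)\ge M$ and $\Phi\le M/2$. By \eqref{eq:grid} and \eqref{eq:Phi}, this implies $R+1+\sum_iu(x_i)\ge M/2$. Thus
\[\phi\cdot\one_C(b)\le\frac2M\cdot\frac{\one_C(a)\one_C(b)}{\mu(C)}\Big(R+1+\sum_iu(x_i)\Big).\]
Replace $\one_\cG$ by $\one_\cB$ and use \eqref{eq:conditional}, averaging over $a$ in the term containing $u(b)$ and over $b$ in all other terms. This bounds the expectation on the right of \eqref{eq:compare} by $O(S/M)$. Therefore $\Prob(\cG)\lesssim S/M+o(1)$, and $M$ is arbitrary.
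\end{proof}

\subsection{Unbounded height}

Assume now that $S\to\infty$. Identity \eqref{eq:Phi} writes $p(a,b)$ as a sum of three terms, each of which leaves $a$ or $b$ undetermined. We use this to show that, when $j$ is free, almost no cell splits $\mu$ into two substantial parts.

\begin{lemma}\label{lemma:split}
Let $\cR$ be the set of cells with $\theta\le\mu(C)\le1-\theta$. Then $\E[\one_\cG\,m(\cR)]=o(S)$.
\end{lemma}

\begin{proof}
By \eqref{eq:Phi}, $p(a,b)=U_1+U_2+U_3$, where $U_1=\Phi$, the term $U_2$ does not involve $b$, and $U_3$ does not involve $a$. Write $\pi=\pi(a,b)$ and define functions on $\Omega$ by
\[W=\pi+|U_1|+|U_2|+|U_3|,\qquad\overline W=\E[W\,|\,\Lambda].\]
Both have integral $O(S)$. Our test function is
\[\tau_\omega=\frac1{\overline W_\omega}\int_\cR(\one_C(a)-\mu(C))(\one_C(b)-\mu(C))\,dm_\omega.\]
We ignore those $\omega$ with $\overline W_\omega=0$, since there $m_\omega(\cR)=0$ on $\cB$. By \eqref{eq:big}, $|\tau|\le2\theta^{-2}$ on $\cB$.

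Fix a large integer $L$. The sum of $M\overline W\one_{W>M\overline W}$ over all powers of two $M$ is at most $2W$. So one of the first $L$ powers of two exceeding $2\theta^{-2}$ satisfies
\[\E\int_\Omega M\overline W\one_{W>M\overline W}\lesssim S/L.\]
For this $M$, let $[U]$ be the point of $[-M\overline W,M\overline W]$ nearest to $U$. Then,
\[\big|[\pi]-[U_1]-[U_2]-[U_3]\big|\le|\pi-p(a,b)|+4M\overline W\one_{W>M\overline W}.\]
For each $i$, Lemma~\ref{lemma:sieve} gives $\E[\one_\cG\int_\Omega\tau[U_i]]=o(S)$. Indeed, for $i=1,2$ we apply it to $b$, with $\phi=(\one_C(a)-\mu(C))[U_i]/\overline W$. We take $Y=(a,F)$ if $i=1$, and let $Y$ consist of the coordinates other than $b$ if $i=2$. For $i=3$, we exchange the roles of $a$ and $b$ in the case $i=2$. Together with \eqref{eq:grid} and $S\to\infty$, this yields
\begin{equation}\label{eq:upper}
\E\Big[\one_\cG\int_\Omega\tau[\pi]\Big]\le O(\theta^{-2}S/L)+o(S).
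\end{equation}

We now bound the same quantity from below. The number $[\pi]$ is the $m_\omega$-measure of the cells of depth less than $M\overline W$ which contain $a$ and $b$. Fix $\theta'<\theta$, and let $\cC'$ be the set of cells of $\cC_{\theta'}$ with depth less than $M\overline W$. By Lemma~\ref{lemma:rare}, up to an error $2\theta^{-2}\rho(\theta')S$, the left side of \eqref{eq:upper} equals
\begin{equation}\label{eq:double}
\E\Big[\one_\cG\int_\Omega\frac1{\overline W}\int_{C\in\cR}\int_{C'\in\cC'}\psi(a)\psi(b)\,dm_\omega\,dm_\omega\,d\omega\Big],
\end{equation}
where $\psi=\one_{C\cap C'}-\mu(C)\one_{C'}$. The mean of $\psi$ under $\mu$ is
\[\bar\psi=\mu(C\cap C')-\mu(C)\mu(C').\]
Since $C$ and $C'$ are nested or disjoint, $\psi-\bar\psi$ is a linear combination of $\one_C-\mu(C)$ and $\one_{C'}-\mu(C')$ with coefficients in $[-1,1]$. By \eqref{eq:big}, integrating out the other cell and dividing by $\overline W$ leaves a coefficient bounded by $2(\theta')^{-2}$. So Lemma~\ref{lemma:sieve} allows us to replace first $\psi(b)$ and then $\psi(a)$ by $\bar\psi$ in \eqref{eq:double}, at a cost of $o(S)$.

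The new integrand $\bar\psi^2$ is non-negative. On $\cB$, a cell of $\cR$ with depth $s$ satisfies $s\theta^2/2\le\E[\pi\,|\,\Lambda]\le\overline W$, so $\cR\subset\cC'$. If $C,C'\in\cR$, then $|\bar\psi|\ge\theta^2$, whether the two cells are nested or disjoint. Comparing with \eqref{eq:upper},
\[\theta^4\,\E\Big[\one_\cG\int_\Omega\frac{m_\omega(\cR)^2}{\overline W}\Big]\lesssim\theta^{-2}\big(L^{-1}+\rho(\theta')\big)S+o(S).\]
Since $L$ and $\theta'$ are arbitrary, the left side is $o(S)$. The lemma follows from the Cauchy-Schwarz inequality, because $\int_\Omega\overline W\lesssim S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unbounded}]
Write $b=x_j$ and $b'=x_j'$. If $b\ne b'$, then $j$ is free for both copies, by the definition of $Z$. Fix $\eta>0$, and let $\cD$ be the set of cells with $\mu(C)>1-\theta$. On $\cB$, we have $m(\cD)\lesssim S$.

Call $y\in A$ \emph{faithful} if the cells of $\cD$ not containing $y$ have measure at most $\eta S$. On $\cB$, each cell of $\cD$ misses $a$ with probability at most $2\theta$ given $\Lambda$, and likewise for $b$ and $b'$. By Lemmas~\ref{lemma:rare} and \ref{lemma:split},
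\[\E[\one_\cG\,m(\cC(a,b)\setminus\cD)]\le\rho(\theta)S+o(S).\]
We may thus discard an event of probability $O((\theta+\rho(\theta))/\eta)+o(1)$ and assume that $a,b,b'$ are faithful and that both $\cC(a,b)\setminus\cD$ and $\cC(a,b')\setminus\cD$ have measure at most $\eta S$.

Put $\tilde h=h+c_0/2$. By \eqref{eq:mass}, two distinct faithful points $y,y'$ satisfy $\tilde h(y)+\tilde h(y')\ge m(\cD)-2\eta S$. So all faithful points, with at most one exception determined by $\Lambda$, have $\tilde h\ge\frac12m(\cD)-\eta S$. On $\cB$, the point $a$ is this exception with probability $o(1)$, and we discard this event too. Since $\tilde h(a)+\tilde h(b)\le m(\cD)+\eta S$, it follows that $\tilde h(b)\le\frac12m(\cD)+2\eta S$, and the same holds for $b'$.

Therefore $\cC(b,b')$ has measure at most $m(\cD)+4\eta S$, and it contains all of $\cD$ apart from measure $2\eta S$. Its symmetric difference with $\cD$ has measure at most $8\eta S$, while that of $\cC(a,b)$ with $\cD$ has measure at most $3\eta S$. Averaging over the grid systems,
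\[\norm{p(b,b')-p(a,b)}\le\int_\Omega|\pi(b,b')-\pi(a,b)|\le11\eta S.\]
Let $n\to\infty$ and then $\theta\to0$. Since $\eta$ is arbitrary, the proposition follows.
\end{proof}

\section{Further remarks}

Theorems~\ref{thm:examples} and \ref{thm:volumes} determine the exponent in Problem~\ref{problem}, but not the exact order of magnitude. The proof works along a sequence of counterexamples and gives no rate for the term $o(1)$. We do not know whether $|V(P)|\gtrsim_d|P|^d$.

It is natural to expect the lower bound $|P|^{d-o(1)}$ on every irreducible algebraic curve which spans $\reals^d$, and we have not proved this. For a rational curve of degree greater than $d$, the determinant acquires an extra factor which can depend on all $d+1$ parameters at once. Lemma~\ref{lemma:split} uses the fact that no factor of $F$ other than $x_j-x_0$ involves both $x_0$ and $x_j$, so this step, as well as the reduction in Section~\ref{sect:height}, would need a new argument.

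Both curves in Theorem~\ref{thm:examples} are orbits of one-parameter groups of volume-preserving affine maps. It would be interesting to know whether every rational normal curve without such a group forces at least $|P|^{d+c}$ volumes for some $c>0$.

\end{document}
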